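# Where to place a convex obstacle in a convex plane domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a convex obstacle $K$ be translated inside a convex plane domain $D$. We prove that the first Dirichlet eigenvalue of $D\setminus(K+x)$ has exactly one local maximizer and no other critical point, and that every minimizing obstacle touches $\partial D$. No symmetry, smoothness or smallness is assumed. This answers Henrot's obstacle placement problem for convex plane domains. We also show that without convexity of $D$ the conjecture on minimizers is false, in every dimension $d\ge2$.

## 1. Introduction

Let $D$ be a bounded domain and $K$ a *convex body*, that is, a compact convex set with nonempty interior. Put
$$A=\{x:\ K+x\subset\overline D\},\qquad \Lambda(x)=\lambda_1\big(D\setminus(K+x)\big),$$
where $\lambda_1$ is the first Dirichlet eigenvalue of the Laplacian. The placement problem asks where $\Lambda$ is largest and where it is smallest. For a ball $K$, Henrot ([10]; [11, §3.5]) posed it as an open problem: show that the minimizing ball touches $\partial D$, show that the maximizing ball is centred at a particular point, and locate these positions.

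### Previous results

For two discs, Hersch [13] showed that the concentric position is the maximizer. Monotonicity in the distance between the centres of two balls is treated in [9, 14, 15].

The strongest general result I know is due to Harrell, Kröger and Kurata [9], for a ball in a convex domain. The maximizing centre lies in the region that moving planes cannot reach, now called the heart of $D$. The minimizing ball either touches $\partial D$ or is centred in the heart. If $D$ has a hyperplane of symmetry, the maximizing centre lies on it and the minimizing ball touches $\partial D$.

El Soufi and Kiwan [6] found the optimal rotations of an obstacle that is concentric with $D$ and has the same dihedral symmetry. Further results by reflection or polarization appear in [1, 4, 5]. Without symmetry, Georgiev and Mukherjee [7] bounded the distance from a maximizing obstacle to the maximum points of the ground state of $D$, when $\max\Lambda/\lambda_1(D)$ is large.

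To my knowledge, even for a disc in a general convex plane domain, neither uniqueness of the maximizer nor contact of the minimizer was known.

### New results

A *contact normal* of an obstacle is the outer unit normal of a supporting line of $D$ that meets the obstacle. The obstacle is *in equilibrium* if, for some nonnegative first eigenfunction $u$ of its complement in $D$, the vector
$$F(u)=\int_{\partial D}|\partial_\nu u|^2\,\nu\,d\sigma$$
is a nonnegative combination of contact normals. Here $\nu$ is the outer normal of $D$. If there is no contact, the condition is $F(u)=0$.

**Theorem A.** *Let $D\subset\mathbb R^2$ be a bounded convex domain and $K$ a convex body such that the compact convex set $A$ has more than one point.*

1. *$\Lambda$ has exactly one local maximizer $x^*$ on $A$. In particular, the maximizing position is unique.*
2. *If $A$ has interior points, then $x^*$ is the only $x\in A$ for which $K+x$ is in equilibrium. On $\operatorname{int}A$, the function $\Lambda$ is $C^1$ and has no critical point other than $x^*$.*
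3. *Every local minimizer of $\Lambda$ is an extreme point of $A$. In particular, a minimizing obstacle touches $\partial D$.*

If $D$ is a polygon, then so is $A$, and part 3 leaves finitely many candidates for the minimum. For example, a minimizing disc is tangent to two nonparallel sides. Henrot and Zucco [12, Problem 3] expected that minimizers among convex obstacles of given perimeter touch the boundary. Part 3 confirms this when $D$ is convex and the minimizer has interior points.

For convex sets, Theorem A also shows that the concentricity assumed in [6] is forced by maximality.

**Corollary B.** *Suppose in addition that $D$ and $K$ are invariant under the rotation by $2\pi/m$ about $0$, for some $m\ge2$. Then $x^*=0$.*

*Suppose further that both have the dihedral symmetry $\mathbb D_m$, with radial functions monotone between consecutive axes, that neither is a disc, that $\partial K$ is $C^2$, and that all rotations of $K$ about $0$ lie in $D$. Then the maximum of $\lambda_1$ over all rigid placements of $K$ is attained exactly when $K$ is concentric with $D$ and their outer vertices lie on the same rays.*

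*Proof.* The unique maximizer is fixed by the rotation, so it is $0$. This applies to every orientation of $K$. Under the further hypotheses, the main theorem of [6] says that the best concentric orientations are exactly the stated ones. ∎

Convexity of $D$ cannot be dropped.

**Theorem C.** *For every $d\ge2$ there is a smooth bounded domain $D\subset\mathbb R^d$, containing a closed unit ball, in which no minimizing unit ball touches $\partial D$.*

Two questions are not settled here: the case of convex domains in dimension $d\ge3$, and whether the superlevel sets of $\Lambda$ are convex.

### Method

The proof uses no reflection. We compare two homothetic obstacles with the *same eigenvalue*. Planar topology forces the difference of the normal derivatives of their eigenfunctions to change sign at most twice on $\partial D$. If both obstacles were in equilibrium, convexity of $D$ would force more sign changes. Finally, if an equilibrium were not the maximizer, shrinking the obstacle would produce a second equilibrium with the same eigenvalue.

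Counting sign changes against vanishing moments is the classical device behind the four-vertex and Sturm–Hurwitz theorems. Planar nodal arguments for uniqueness of critical points of solutions appear, for example, in [3].

## 2. Ground states and the first variation

In §§2–5, $D$ is a bounded convex plane domain and $\delta(y)=\operatorname{dist}(y,\mathbb R^2\setminus D)$. An *obstacle* is a convex body $K\subsetneq\overline D$, and $\lambda(K)=\lambda_1(D\setminus K)$. A *copy* of $K$ is a set $sK+x$ with $s>0$.

We write $h_C(n)=\sup_{y\in C}y\cdot n$ and $\ell_n=\{y:y\cdot n=h_D(n)\}$. Thus a unit vector $n$ is a contact normal of $K$ when $h_K(n)=h_D(n)$.

A *ground state* of $K$ is a nonzero, nonnegative first eigenfunction of $D\setminus K$, extended by zero. It is *normalized* if its $L^2$ norm is $1$. The set $D\setminus K$ may be disconnected, so normalized ground states need not be unique. We use three standard facts.

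**(F1)** If $U$ is bounded and open and $v\in H^1(\mathbb R^2)\cap C(\mathbb R^2)$ vanishes on $\partial U$, then $v1_U\in H_0^1(U)$.

**(F2)** A ground state $u$ is continuous on $\mathbb R^2$, and each component of $\{u>0\}$ is a component of $D\setminus K$.

**(F3)** If obstacles $K_j$ converge to an obstacle $K$ in the Hausdorff metric, then $\lambda(K_j)\to\lambda(K)$. Normalized ground states of $K_j$ have a subsequence converging uniformly to a normalized ground state of $K$.

For (F3), compactly supported test functions give $\limsup\lambda(K_j)\le\lambda(K)$. The sets $D\setminus K_j$ satisfy a uniform exterior cone condition, so the ground states are uniformly Hölder continuous [8, Ch. 8]. Compactness, (F1) and lower semicontinuity of the energy give the rest.

**Lemma 1.** *Let $u$ be a ground state of $K$. There is a bounded function $g\ge0$ on $\partial D$, vanishing on $K\cap\partial D$, with the following properties.*

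*(a) For almost every $b\in\partial D$ and every $z\in\mathbb R^2$,*
$$\lim_{t\downarrow0}\frac{u(b+tz)}t=g(b)\,(z\cdot\nu(b))_-,\qquad\text{where } a_\pm=\max(\pm a,0).$$

*(b) If $\varphi\in H^1(\mathbb R^2)\cap C_c(\mathbb R^2)$ vanishes on $K$, then*
$$\int\nabla u\cdot\nabla\varphi-\lambda(K)\int u\varphi=-\int_{\partial D}g\varphi\,d\sigma. \tag{1}$$

*(c) If $u_j\to u$ as in (F3), then $u_j\le C\delta$ with $C$ independent of $j$. Each point of $\partial D\setminus K$ has a neighbourhood in which $|u_j-u|\le\varepsilon_j\delta$, with $\varepsilon_j\to0$.*

*Proof.* Let $t$ be the distance to a supporting line of $D$. Comparison with $\lambda(K)\|u\|_\infty\,t(\operatorname{diam}D-t/2)$ gives $u\le C\delta$. This also proves the first claim in (c).

(a) By interior estimates, $\nabla u$ is bounded near each point of $\partial D\setminus K$. There $u|_D$ is the sum of a $C^1$ Newtonian potential and a harmonic function with bounded gradient. By Fatou's theorem for domains with rectifiable boundary, $\nabla u$ has nontangential limits almost everywhere on $\partial D\setminus K$. Since $0\le u\le C\delta$, these limits have the form $-g\nu$ with $0\le g\le C$. This gives (a) off $K$.

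At all but countably many $b\in K\cap\partial D$, the curves $\partial K$ and $\partial D$ have the same tangent. At such a point, $b+tz\in K$ for small $t>0$ if $z\cdot\nu<0$, and $b+tz\notin D$ otherwise. So (a) holds with $g(b)=0$.

(b) For $\varphi\in C_c^\infty(\mathbb R^2\setminus K)$, integrate by parts over dilates of $D$ about an interior point, and let them increase to $D$. Dominated convergence gives (1). For general $\varphi$, mollify the functions $(\varphi_\pm-\varepsilon)_+$ and pass to the limit.

(c) Let $y\in D$ be close to the given point, and let $b$ be a nearest point of $\partial D$ to $y$. For some fixed $r>0$, the disc $B(b,r)$ misses $K$ and all $K_j$ with $j$ large. Choose coordinates $(s,t)$ at $b$ with $D\subset\{t>0\}$ and $y=(0,\delta(y))$.

The function $\psi=s^2+3rt-2t^2$ satisfies $\Delta\psi=-2$. It is nonnegative on the upper half-disc of radius $r$, and at least $r^2$ on its circular boundary. Both $u_j-u$ and its Laplacian tend to zero uniformly on $D\cap B(b,r)$. Hence $|u_j-u|\le o(1)\psi$ there. Now evaluate at $y$. ∎

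We discard the null sets on which (a) fails, and interpret $F(u)$ as $\int_{\partial D}g^2\nu\,d\sigma$.

For a unit vector $n$ that is not a contact normal, define the *cap*
$$C_K(n)=\{y\in D:\ y\cdot n>h_K(n)\}.$$
Caps are nonempty and convex, and their union is $D\setminus K$.

**Lemma 2.** *For each ground state there is an open arc $\gamma\subset\partial D\setminus K$, not contained in a line, such that $g$ does not vanish almost everywhere on any subarc. In particular, $g$ cannot vanish almost everywhere outside two parallel lines.*

*Proof.* By (F2), $u>0$ on some cap $C_K(n)$. Let $\gamma=\partial D\cap\{y\cdot n>h_K(n)\}$. This arc is cut off by a line passing through $D$, so it is not contained in a line.

Suppose $g=0$ almost everywhere on a subarc. By (1), $\Delta u+\lambda(K)u=0$ in a small disc centred on that subarc. Then $u$ is analytic in the disc and zero outside $D$, so it vanishes in the disc. This contradicts positivity on the cap. The last assertion follows because $\gamma$ is connected. ∎

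The next lemma is a Hadamard formula that remains valid at contact positions.

**Lemma 3.** *Suppose $K+te$ is an obstacle for all small $t\ge0$. Every sequence $t_j\downarrow0$ has a subsequence along which*
$$\frac{\lambda(K+t_je)-\lambda(K)}{t_j}\longrightarrow F(u)\cdot e$$
*for some normalized ground state $u$ of $K$.*

*Proof.* Take normalized ground states $u_j$ of $K+t_je$ converging to $u$ as in (F3). Apply (1) to $u$ with $\varphi=u_j(\cdot+t_je)$, and to $u_j$ with $\varphi=u(\cdot-t_je)$. Subtraction gives
$$\big(\lambda(K+t_je)-\lambda(K)\big)\int u\,u_j(\cdot+t_je)=\int_{\partial D}\big[g_j(b)u(b-t_je)-g(b)u_j(b+t_je)\big]d\sigma(b).$$
The integral on the left tends to $1$. By Lemma 1, the integrand on the right, divided by $t_j$, is uniformly bounded. Off $K$ it converges almost everywhere to
$$g^2(e\cdot\nu)_+-g^2(e\cdot\nu)_-=g^2\,e\cdot\nu.$$
On $K$, where $g=0$, it converges almost everywhere to zero. Dominated convergence finishes the proof. ∎

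For $x\in\operatorname{int}A$, the set $D\setminus(K+x)$ is connected and its normalized ground state is unique. By Lemma 1(c), $F$ is continuous in $x$. Hence
$$\Lambda\in C^1(\operatorname{int}A),\qquad\nabla\Lambda=F. \tag{2}$$

Call an obstacle *loose* if some translate of it lies in the open set $D$.

**Lemma 4.** *A loose obstacle that locally maximizes $\lambda$ among its translates in $\overline D$ is in equilibrium.*

*Proof.* Choose $x$ with $K+x\subset D$. The contact normals form a compact set on which $x\cdot n<0$. So the convex cone $N$ that they generate is closed. (If there are none, $N=\{0\}$.)

Let $v_1,\dots,v_k$ be the normalized ground states supported on single components of $D\setminus K$. Near a point of $\partial D\setminus K$, at most one of them is nonzero. Thus $F(\sum c_iv_i)=\sum c_i^2F(v_i)$. Consequently, the values of $F$ on normalized ground states form a compact convex set $\mathcal F$.

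Suppose $\mathcal F\cap N=\emptyset$. Then there is $e$ with $e\cdot F>0$ on $\mathcal F$ and $e\cdot n\le0$ on $N$. Adding a small positive multiple of $x$, we may assume $e\cdot n<0$ for all contact normals. By compactness, $h_K(n)+te\cdot n\le h_D(n)$ for all unit $n$ and all small $t>0$. So $K+te$ is an obstacle, and Lemma 3 contradicts local maximality. ∎

## 3. Two copies with the same eigenvalue

**Lemma 5.** *Let $K_0$ and $K_1=sK_0+x$ be distinct obstacles.*

*(a) The sets $D\setminus K_0$ and $D\setminus K_1$ have no common component.*

*(b) If neither obstacle contains the other, then $K_0\setminus K_1$ is path-connected, and it meets $\ell_n$ for every contact normal $n$ of $K_0$.*

*Proof.* (a) Suppose $U$ is a common component. It contains a cap $C_{K_0}(n_0)$. Let $J$ be the component of $\{n\in S^1:h_{K_0}(n)<h_D(n)\}$ containing $n_0$. Caps with nearby normals overlap, so $C_{K_0}(n)\subset U$ for all $n\in J$.

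Since $K_1$ misses $U$ and is the closure of its interior, $h_{K_1}\le h_{K_0}$ on $J$. For $n\in J$, the cap $C_{K_1}(n)$ therefore meets $U$, and so lies in $U$. This gives the reverse inequality. Hence
$$(1-s)h_{K_0}(n)=x\cdot n\qquad(n\in\overline J).$$
If $s=1$, then $x=0$, which is excluded. So $h_{K_0}$ agrees with a linear function on $\overline J$. Because $K_0$ has positive width in every direction, $\overline J$ contains no antipodal pair. It is therefore an arc shorter than $\pi$. At its endpoints $h_D=h_{K_0}$, so sublinearity of $h_D$ gives $h_D\le h_{K_0}$ on $J$. This contradicts the definition of $J$.

(b) Let $Ty=sy+x$. If $T$ had a fixed point in either body, the bodies would be nested. So $T$ is a translation, or a homothety whose centre lies outside both.

Consider the lines parallel to the translation, or the rays from the centre, oriented so that $T$ moves points forward. If one of them meets $K_0$ in a segment $I$, it meets $K_1$ in $TI$. The set $I\setminus TI$ is an interval containing the rear endpoint of $I$. These rear endpoints form an arc of $\partial K_0$. Thus $K_0\setminus K_1$ is path-connected.

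Now let $n$ be a contact normal of $K_0$, and suppose $K_0\cap\ell_n\subset K_1$. Then $\ell_n$ also supports $K_1$, and $K_1\cap\ell_n=T(K_0\cap\ell_n)$. So $T^{-1}$ maps the compact interval $K_1\cap\ell_n$ into itself and has a fixed point there. This was excluded. ∎

Two disjoint subsets of a Jordan curve *interlace* if there are four points, in cyclic order, belonging alternately to the two sets.

**Lemma 6 (two sign changes).** *Let $K_0\ne K_1$ be obstacles that are copies of each other, with $\lambda(K_0)=\lambda(K_1)$. Let $u_0,u_1$ be any ground states, not necessarily normalized.*

*(a) Neither obstacle contains the other.*

*(b) The subsets of $\partial D$*
$$S^+=\{g_1>g_0\}\cup\big(\partial D\cap(K_0\setminus K_1)\big),\qquad S^-=\{g_1<g_0\}\cup\big(\partial D\cap(K_1\setminus K_0)\big)$$
*are disjoint and do not interlace.*

*(c) If $g_0=g_1$ almost everywhere on a relatively open set $\Gamma\subset\partial D$, then $g_0=g_1=0$ almost everywhere on $\Gamma$.*

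*Proof.* Write $\lambda$ for the common eigenvalue and put $w=u_1-u_0$. We first show:
$$\text{every component }U\text{ of }\{w>0\}\text{ meets }K_0\setminus K_1. \tag{3}$$
Certainly $U\subset D\setminus K_1$. If $U$ also misses $K_0$, then $\Delta w+\lambda w=0$ in $U$. By (F1), $w1_U$ belongs to $H_0^1(U)$ and has Rayleigh quotient $\lambda$. It is therefore a ground state of both obstacles. By (F2), $U$ is a common component, contrary to Lemma 5(a). This proves (3).

(a) Apply (3) with $u_0$ replaced by a small multiple, so that $\{w>0\}\ne\emptyset$. Then $K_0\setminus K_1\ne\emptyset$. The other case is symmetric.

(b) Put
$$P^+=\{w>0\}\cup(K_0\setminus K_1)\cup S^+,\qquad P^-=\{w<0\}\cup(K_1\setminus K_0)\cup S^-.$$
The set $P^+$ misses $K_1$, and $P^-$ misses $K_0$. Outside $K_0\cup K_1$ they are defined by opposite strict inequalities. So they are disjoint.

If $g_1(b)>g_0(b)$, then $w(b-t\nu(b))>0$ for small $t>0$, by Lemma 1(a). Together with (3) and Lemma 5(b), this shows that $P^+$ is path-connected. The same holds for $P^-$. Two disjoint paths in the closed topological disc $\overline D$ cannot join interlacing pairs of boundary points. This proves (b).

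(c) At points of $K_0\cup K_1$, one of $g_0,g_1$ is zero, so there is nothing to prove. Let $b\in\Gamma\setminus(K_0\cup K_1)$. By (1), $\Delta w+\lambda w=0$ in a full disc about $b$. Since $w=0$ outside $D$, analyticity gives $w=0$ on the component $G$ of $D\setminus(K_0\cup K_1)$ adjacent to $b$.

By (F2), the function $u_0=u_1$ is either positive throughout $G$ or zero throughout $G$. At each point of $\partial G$, one of $u_0,u_1$ vanishes, so by continuity both do. In the positive case, $G$ is therefore a component of both $\{u_0>0\}$ and $\{u_1>0\}$. This contradicts (F2) and Lemma 5(a). So both functions vanish near $b$. ∎

**Lemma 7.** *Let $S^+,S^-\subset\partial D$ be disjoint and not interlacing. There is $(\alpha,e)\ne(0,0)$ in $\mathbb R\times\mathbb R^2$ such that*
$$\xi(n)=\alpha h_D(n)+e\cdot n$$
*is nonnegative for every outer normal $n$ at a point of $S^+$, and nonpositive for every outer normal at a point of $S^-$.*

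*Proof.* A change of origin only changes $e$, so assume $0\in D$. The pairs $(b,n)$, with $n$ an outer unit normal at $b\in\partial D$, form a topological circle. Indeed, $b+n$ parametrizes the outer parallel curve of $D$.

The projection $(b,n)\mapsto b$ is monotone. So the preimages of $S^\pm$ are disjoint and do not interlace. They therefore lie in two complementary closed arcs, one of which may be a point.

The map $(b,n)\mapsto n/h_D(n)$ runs monotonically once around the boundary of the polar body of $D$, which is a convex curve. Take the line through the images of the two endpoints of the arcs, or a supporting line if those images coincide. This line weakly separates the images of the two arcs. Write it as $\{z:\alpha+e\cdot z=0\}$ with the appropriate sign, and multiply by $h_D(n)>0$. ∎

## 4. Every equilibrium is the global maximizer

Let $K$ be in equilibrium, with ground state $u$. By Carathéodory's theorem,
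$$F(u)=\sum_ka_kn_k,\qquad a_k>0,$$
with zero, one or two linearly independent contact normals $n_k$. Fix such a representation and define the *pressure*
$$p=\int_{\partial D}g^2h_D(\nu)\,d\sigma-\sum_ka_kh_D(n_k).$$
By the equilibrium equation, $p$ does not depend on the origin. Replacing $u$ by $cu$ multiplies the $a_k$ and $p$ by $c^2$.

**Proposition 8.** *Two distinct copies of a convex body, both in equilibrium with positive pressure, have different eigenvalues.*

*Proof.* Suppose that $K_0,K_1$ are such copies and that their eigenvalues agree. Scale the ground states so that both pressures equal $1$. Take $S^\pm$ from Lemma 6 and $\xi$ from Lemma 7. The equilibrium equations give
$$\int_{\partial D}g_i^2\,\xi(\nu)\,d\sigma-\sum_ka_{ik}\,\xi(n_{ik})=\alpha\qquad(i=0,1). \tag{4}$$
Subtracting,
$$\int_{\partial D}(g_1^2-g_0^2)\,\xi(\nu)\,d\sigma+\sum_ka_{0k}\,\xi(n_{0k})-\sum_ka_{1k}\,\xi(n_{1k})=0.$$
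The integrand is nonnegative. By Lemmas 6(a) and 5(b), each $n_{0k}$ is a normal at a point of $S^+$, so $\xi(n_{0k})\ge0$. Likewise $\xi(n_{1k})\le0$. Hence all $\xi(n_{ik})$ vanish, and $g_0=g_1$ almost everywhere outside the closed set
$$Z=\bigcup_{\xi(n)=0}(\partial D\cap\ell_n).$$
By Lemma 6(c), $g_0=0$ almost everywhere outside $Z$. On $Z$ we have $\xi(\nu)=0$ almost everywhere. So (4) gives $\alpha=0$. But then $Z$ lies in two lines parallel to $e$, contrary to Lemma 2. ∎

The pressure can fail to be positive only when the obstacle is wedged between two supporting lines. In that case a direct comparison is available.

**Lemma 9.** *Let $K$ be in equilibrium. Then $p>0$, or*
$$\lambda(K')<\lambda(K)\quad\text{for every obstacle }K'=sK+x\ne K\text{ with }s\ge1. \tag{5}$$

*Proof.* If there is at most one $n_k$, choose the origin in $K$, on the line $\ell_{n_1}$ if there is one. If there are two, choose the origin at $\ell_{n_1}\cap\ell_{n_2}$. In each case
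$$p=\int_{\partial D}g^2h_D(\nu)\,d\sigma.$$
Let $\gamma$ be the arc of Lemma 2. We claim that either (5) holds, or
$$g^2h_D(\nu)\ge0\ \text{almost everywhere},\quad\text{and}\quad0\notin\gamma. \tag{6}$$

If $0\in K$, then (6) is immediate. Otherwise there are two normals. Put
$$Q=\{y:\ y\cdot n_1\le0,\ y\cdot n_2\le0\}\supset\overline D,\qquad L=K+Q.$$
The set $L$ is closed and convex. The cone $Q$ contains no line and $0\notin K$, so $0\notin L$.

We check that $D\cap\partial L\subset K$. Let $y=k+z\in D\cap\partial L$ with $k\in K$ and $z\in Q$, and let $m$ be an outer unit normal of $L$ at $y$. Since $y+Q\subset L$, the vector $m$ is a nonnegative combination of $n_1,n_2$. It equals neither, because $y\cdot n_i<0=h_L(n_i)$. Thus $m\cdot z'<0$ for all nonzero $z'\in Q$. But $k\in L$ gives $m\cdot z\ge0$. So $z=0$ and $y\in K$.

*Case 1: $u$ is positive somewhere in $D\setminus L$.* The component $U$ of $D\setminus K$ containing such a point misses $\partial L$, and hence misses $L$. Let $K'=sK+x$ be an obstacle with $s\ge1$. Then $x\cdot n_i=h_{K'}(n_i)\le0$, so $x\in Q$ and
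$$K'=K+(s-1)K+x\subset L.$$
Hence $u1_U$ is a test function for $K'$, and $\lambda(K')\le\lambda(K)$. If equality holds, $u1_U$ is a ground state of $K'$. Then (F2) and Lemma 5(a) force $K'=K$. So (5) holds.

*Case 2: $u=0$ outside $L$.* Then $u$ vanishes near $0$, so $0\notin\gamma$. If $g(b)>0$, then $b\in L\setminus K$. Write $b=k+z$ with $k\in K$ and $0\ne z\in Q$. Choose $k_i\in K\cap\ell_{n_i}$. These two nonzero vectors generate $Q$, so $z=t_1k_1+t_2k_2$ with $t_i\ge0$ not both zero. Since $k,k_1,k_2\in\overline D$,
$$0\le z\cdot\nu(b)\le(t_1+t_2)\,h_D(\nu(b)).$$
So (6) holds, and the claim is proved.

It remains to see that (6) implies $p>0$. Otherwise $h_D(\nu)=0$ on a dense subset of $\gamma$. At these points the tangent to $\partial D$ passes through $0$. By convexity, such points lie on at most two lines through $0$, and hence so does $\gamma$. As $\gamma$ is connected and misses $0$, it lies in one line. This contradicts Lemma 2. ∎

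**Proposition 10.** *If a loose obstacle $K$ is in equilibrium, then $\lambda(K')<\lambda(K)$ for every other translate $K'\subset\overline D$.*

*Proof.* Suppose that some translate $K'\ne K$ in $\overline D$ has $\lambda(K')\ge\lambda(K)$. Then (5) fails, so $K$ has positive pressure. Consider
$$\mathcal S=\{(s,x):\ 0<s\le1,\ \ sK+x\subset\overline D,\ \ \lambda(sK+x)\ge\lambda(K)\}.$$
We have $\lambda(K)>\lambda_1(D)$. Since points have zero capacity, $\lambda(sK+x)\to\lambda_1(D)$ as $s\to0$, uniformly in $x$. With (F3), this shows that $\mathcal S$ is compact.

Let $s_*$ be the least value of $s$ on $\mathcal S$. Choose a corresponding obstacle $K_1=s_*K+x$, taking $K_1=K'$ if $s_*=1$. Thus $K_1\ne K$.

No obstacle of scale $s_*$ has eigenvalue greater than $\lambda(K)$. Otherwise, shrinking it slightly about an interior point would contradict the minimality of $s_*$. Hence $\lambda(K_1)=\lambda(K)$, and $K_1$ maximizes $\lambda$ among its own translates. It is loose because $s_*\le1$. By Lemma 4, it is in equilibrium.

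Finally, $K$ is a different copy of $K_1$, at least as large and with the same eigenvalue. So (5) fails for $K_1$, and $K_1$ has positive pressure. This contradicts Proposition 8. ∎

## 5. Sliding along an edge, and the proof of Theorem A

**Proposition 11.** *Let $e\ne0$, and suppose the obstacles $K+te$, $0\le t\le T$, have a common contact normal $n$. Then $f(t)=\lambda(K+te)$ is strictly quasiconcave:*
$$f(t')>\min\{f(t),f(t'')\}\qquad\text{whenever }t<t'<t''.$$

*Proof.* It suffices to prove the following statement.

$(*)$ There are no $t_0<t_1$ such that $f(t_0)=f(t_1)$ and $f\le f(t_0)$ on $[t_0,t_1]$.

Indeed, since $f$ is continuous, $(*)$ excludes $f(t')<\min\{f(t),f(t'')\}$. So $f$ is quasiconcave. It also excludes intervals on which $f$ is constant, which gives strictness.

Suppose such $t_0,t_1$ exist, and put $K_i=K+t_ie$. Apply Lemma 3 at $K_0$ in direction $e$, and at $K_1$ in direction $-e$. This gives ground states with
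$$F(u_0)\cdot e\le0\le F(u_1)\cdot e.$$
Put $\Gamma_\pm=\{b\in\partial D:\pm\nu(b)\cdot e>0\}$ and $m_i^\pm=\int_{\Gamma_\pm}g_i^2|\nu\cdot e|\,d\sigma$. Then
$$m_0^+\le m_0^-,\qquad m_1^-\le m_1^+.$$
Since $n\perp e$, the set $\Gamma_+\cup\Gamma_-$ agrees with $\partial D\setminus(\ell_n\cup\ell_{-n})$ up to a null set. So Lemma 2 gives $m_0^->0$ and $m_1^+>0$.

With respect to the direction $e$, let $k_0$ be the rear endpoint of $K_0\cap\ell_n$, and $k_1$ the front endpoint of $K_1\cap\ell_n$. Then $k_0\in K_0\setminus K_1$ and $k_1\in K_1\setminus K_0$. For any $b_\pm\in\Gamma_\pm$, the points $k_0,k_1,b_+,b_-$ are in cyclic order on $\partial D$.

Apply Lemma 6(b) to $cu_0$ and $u_1$. For every $c>0$, at least one of the following holds:
$$g_1\le cg_0\ \text{a.e. on }\Gamma_+,\qquad\quad g_1\ge cg_0\ \text{a.e. on }\Gamma_-.$$
Each condition defines a closed subset of $(0,\infty)$. The first fails for small $c$, and the second fails for large $c$. By connectedness, both hold for some $c$. For that $c$,
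$$m_1^+\le c^2m_0^+\le c^2m_0^-\le m_1^-\le m_1^+.$$
Equality holds throughout, so $g_1=cg_0$ almost everywhere outside $\ell_n\cup\ell_{-n}$. By Lemma 6(c), $g_0$ vanishes almost everywhere there. This contradicts Lemma 2. ∎

**Proof of Theorem A.** Consider a segment contained in the topological boundary $\partial A$. The obstacle at its midpoint has a contact normal $n$. The affine function $h_D(n)-h_K(n)-x\cdot n$ is nonnegative on the segment and zero at the midpoint, so it vanishes on the whole segment. By Proposition 11, $\Lambda$ is strictly quasiconcave on every segment in $\partial A$.

If $A$ has empty interior, it is such a segment, and parts 1 and 3 follow.

Otherwise all the obstacles $K+x$, $x\in A$, are loose. A maximizer exists by (F3). By Lemma 4, every local maximizer is in equilibrium. By Proposition 10, every equilibrium is the strict global maximizer. Together with (2), this proves parts 1 and 2.

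A local minimizer in $\operatorname{int}A$ would be a critical point, hence the strict global maximizer, which is impossible. A point of $\partial A$ that is not extreme lies in the relative interior of a segment in $\partial A$. By strict quasiconcavity, it is not a local minimizer. This proves part 3. ∎

## 6. Proof of Theorem C

We surround the ball with a cage of fixed balls. As in Earnshaw's theorem in electrostatics, the symmetric position is a strict local minimizer of capacity. We transfer this to the eigenvalue, and then block distant positions with tiny holes.

Let $B\subset\mathbb R^d$ be the closed unit ball, and $B_R$ the open ball of radius $R$ about $0$. Let $H$ be the union of the $2d$ balls $B\pm4e_i$. For $|x|\le1$ put $E_x=H\cup(B+x)$.

Let $\Phi$ be the standard fundamental solution of $-\Delta$, and let $I(\mu)=\iint\Phi(y-z)\,d\mu(y)\,d\mu(z)$. Let $\mu_x$ be the equilibrium probability measure of $E_x$, and put $W(x)=I(\mu_x)$. We use three classical facts.

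- The measure $\mu_x$ minimizes $I$ among finite-energy signed measures of total mass one on $E_x$.
- The function $G_x=W(x)-\Phi*\mu_x$ is continuous, zero on $E_x$, and positive elsewhere.
- Every nonnegative continuous function that vanishes on $E_x$ and is harmonic elsewhere is a multiple of $G_x$. This follows from Bôcher's theorem at infinity [2] and the maximum principle.

**Step 1. There is $\rho\in(0,1)$ such that $W(x)<W(0)$ for $0<|x|\le\rho$.**

Split $\mu_0=\mu_B+\mu_H$ according to its support, and put $V=\Phi*\mu_H$. Let $\mu^x$ be obtained from $\mu_0$ by translating $\mu_B$ by $x$. Then
$$I(\mu^x)=I(\mu_B)+I(\mu_H)+2\int V(y+x)\,d\mu_B(y).$$
This is harmonic in $x$, and invariant under permutations and sign changes of the coordinates. Its gradient at $0$ therefore vanishes. Its Hessian at $0$ is scalar and trace-free, so it vanishes too. Hence $I(\mu^x)=W(0)+O(|x|^3)$.

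Let $q_x$ be the function $x\cdot\nabla V$ on $B$, minus its mean value. For some $c>0$,
$$\int_Bq_x^2\ge c|x|^2.$$
Otherwise some directional derivative of $V$ would be constant on $B$. It would then be constant on $\mathbb R^d\setminus H$ by analyticity, and zero by decay. But $V$ is not constant on any line missing $H$, because it exceeds its limit at infinity, which is $0$ or $-\infty$.

Let $\eta_x$ be the measure $q_x1_B\,dy$ translated by $x$. It has total mass zero, and $I(\eta_x)\le C|x|^2$. For $y\in B$,
$$(\Phi*\mu^x)(y+x)=W(0)+V(y+x)-V(y)=W(0)+x\cdot\nabla V(y)+O(|x|^2).$$
Consequently, for fixed $\tau>0$,
$$W(x)\le I(\mu^x-\tau\eta_x)\le W(0)-(2c\tau-C\tau^2)|x|^2+O(|x|^3).$$
Choosing $\tau$ small proves Step 1.

**Step 2. For all large $R$,**
$$\lambda_1(B_R\setminus E_x)>\lambda_1(B_R\setminus E_0)\qquad\text{whenever }\rho/2\le|x|\le\rho. \tag{7}$$

Suppose (7) fails for sequences $R_j\to\infty$ and $x_j\to x$. Let $u_j$ and $v_j$ be the positive first eigenfunctions of $B_{R_j}\setminus E_0$ and $B_{R_j}\setminus E_{x_j}$. Extend them by zero and normalize them to equal $1$ at $6e_1$. Their eigenvalues satisfy $\lambda_j\ge\lambda_j'$, and both tend to zero.

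Harnack's inequality on spheres of radius at least $6$ and the maximum principle give locally uniform bounds. By interior and boundary estimates, a subsequence converges locally uniformly:
$$u_j\to aG_0,\qquad v_j\to a'G_x,\qquad a,a'>0.$$
In $B_{R_j}$, the distributions $m_j=\Delta u_j+\lambda_ju_j$ and $m_j'=\Delta v_j+\lambda_j'v_j$ are positive measures, supported on $\partial E_0$ and $\partial E_{x_j}$ respectively. They converge weakly to $a\mu_0$ and $a'\mu_x$. Green's identity gives
$$(\lambda_j'-\lambda_j)\int u_jv_j=\int u_j\,dm_j'-\int v_j\,dm_j.$$
The right side tends to
$$aa'\Big(\int G_0\,d\mu_x-\int G_x\,d\mu_0\Big)=aa'\big(W(0)-W(x)\big)>0.$$
This contradicts $\lambda_j\ge\lambda_j'$.

**Step 3. Construction of $D$.**

Fix $R$ as in Step 2. By continuity and compactness, the two sides of (7) differ by at least some $\kappa>0$.

Consider the balls $B+x\subset\overline{B_R\setminus H}$ with $|x|\ge\rho$. Each has an interior point $z$ with $|z|>1+\rho/2$. By compactness, there is a finite set $Z\subset B_R\setminus H$ of such points that meets the interior of every one of these balls.

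Let $D$ be $B_R\setminus H$ with the closed balls of radius $\varepsilon$ about the points of $Z$ removed. For small $\varepsilon$, the domain $D$ is smooth and connected, and it contains $\overline{B_{1+\rho/2}}$. Since points have zero capacity, for small $\varepsilon$ we also have
$$\lambda_1(D\setminus B)<\lambda_1(B_R\setminus E_0)+\kappa.$$
Every unit ball $B+x\subset\overline D$ has $|x|<\rho$. If $|x|\ge\rho/2$, then
$$\lambda_1\big(D\setminus(B+x)\big)\ge\lambda_1(B_R\setminus E_x)\ge\lambda_1(B_R\setminus E_0)+\kappa>\lambda_1(D\setminus B).$$
So every minimizing ball has $|x|<\rho/2$, and it does not touch $\partial D$. ∎
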